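\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\h}{\mathfrak{h}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}

\title{On the Hodge conjecture for Satake's abelian tenfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The exterior powers of a hermitian space of signature $(1,n)$ define families of abelian varieties over the complex ball. For $n=5$, the third exterior power gives five-dimensional families of abelian tenfolds whose very general member has no non-trivial endomorphisms, but has exceptional Hodge classes on its fourth power. We prove the Hodge conjecture and the general Hodge conjecture for all powers of these very general tenfolds when the hermitian space is defined over $\QQ(\sqrt{-1})$ or $\QQ(\sqrt{-3})$. The cycles come from a web of quadric surfaces.
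\end{abstract}

\maketitle

\section{Introduction}

An abelian variety may carry exceptional Hodge classes because of its endomorphisms. This is the case of Weil classes, whose algebraicity is now known in dimension four and for split sixfolds \cite{Sch88,Mar25,FF25}. Exceptional classes also appear when the Hodge group acts on the first cohomology through a representation other than the standard one. Satake's classification \cite{Sat65} contains two series of such representations: the spin representations, and the exterior powers for $\SU(1,n)$. This note is about the second series.

We first define the varieties in question. Let $K$ be an imaginary quadratic field with an embedding $\tau\colon K\to\CC$. For a $K$-vector space $V$ we put $V_\tau=V\otimes_{K,\tau}\CC$. Let $(V,h)$ be a hermitian space over $K$ of signature $(1,n)$, with $n\geq1$, and let $\BB$ be the ball of positive lines $z\subset V_\tau$. For $z\in\BB$ and $0\leq k\leq n+1$, the decomposition
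\[
\textstyle\bigwedge^kV_\tau=\bigl(z\wedge\bigwedge^{k-1}z^\perp\bigr)\oplus\bigwedge^kz^\perp ,
\]
with summands of types $(1,0)$ and $(0,1)$, makes $\bigwedge_K^kV$ a polarizable Hodge structure of weight one. We call $A_k(z)$ the corresponding abelian variety, defined up to isogeny. Let $E$ be an elliptic curve with complex multiplication by $K$ such that $H^1(E)_\tau$ has type $(1,0)$. Once a $K$-basis of $H^1(E)$ is chosen, we have isomorphisms of Hodge structures
\[
s_k\colon H^1(A_k(z))(1-k)\xrightarrow{\ \sim\ }\textstyle\bigwedge_K^kH^1(A_1(z))\otimes_KH^1(E)^{\otimes_K(k-1)}
\]
for $1\leq k\leq n+1$. The target is a direct summand of $H^{2k-1}(A_1(z)\times E^{k-1})$. We say that $z$ is \emph{Hodge generic} if the Hodge group of $A_1(z)$ contains $\SU(V)$. A very general point of $\BB$ has this property.

The first case in which $\bigwedge^k$ is symplectic, apart from $n=1$, is $(n,k)=(5,3)$. The Hodge star is then a $K$-antilinear operator on $\bigwedge^3_KV$ which commutes with $\SU(V)$, and whose square is $-\det h$ up to a norm from $K$. If $-\det h$ is a norm, we may normalize it to be an involution, and $A_3(z)$ is isogenous to the square of an abelian tenfold $T(z)$. We call $T(z)$ a \emph{Satake tenfold}.

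For Hodge generic $z$, the Hodge group of $T(z)$ is a form of $\SL_6/\mu_3$ acting on $\bigwedge^3\CC^6$, and so $\operatorname{End}(T(z))=\mathbb Z$. The quartic invariant of trivectors in six variables gives a Hodge class
\[
\kappa(z)\in\operatorname{Sym}^4H^1(T(z))\subset H^4(T(z)^4).
\]
It is not a polynomial in divisor classes, because $\mathrm{Sp}_{20}$ has no invariant quartic form.

The Hodge conjecture predicts that each $s_k$ is algebraic. For $k=n+1$ this is a statement about Weil classes on $A_1(z)\times E^{n-1}$. Schoen \cite{Sch88} constructed classes of this kind from symmetric powers of cyclic covers of curves. For the other values of $k$, the varieties $A_k(z)$ have been studied through Hodge theory. Van Geemen \cite{vG01} found them among the factors of the Kuga--Satake varieties of K3 surfaces with complex multiplication, and Abdulali \cite{Abd} showed that the effective Tate twists of the Hodge structures attached to $\SU(1,n)$ occur in the cohomology of abelian varieties. A recent announcement that all Kuga--Satake correspondences of K3 surfaces are algebraic \cite{OAI} has been withdrawn, and we make no use of it. We know of no published construction of cycles representing $\kappa(z)$ at a Hodge generic point.

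\begin{theorem}\label{thm:main}
Let $K$ be $\QQ(\sqrt{-1})$ or $\QQ(\sqrt{-3})$. Assume that $n\leq4$, or that $n=5$ and $-\det h$ is a norm from $K$.
\begin{enumerate}
\item For every $z\in\BB$ and every $k$, the isomorphism $s_k$ is induced by an algebraic cycle.
\item If $z$ is Hodge generic, the Hodge conjecture and the general Hodge conjecture hold for every product of copies of $A_0(z),\dots,A_{n+1}(z)$.
\end{enumerate}
\end{theorem}

The essential case is $(n,k)=(5,3)$. By Deligne--Mostow \cite{DM86}, we may assume that $A_1(z)$ is a factor of the Jacobian of a cyclic cover $C$ of $\PP^1$ with eight branch points. We show that a finite quotient of $C^3\times E^2$ is birational to a bundle of quadric surfaces over a three-dimensional torus. The threefold which parametrizes the rulings is fibred in surfaces, and the relevant part of their second cohomology has no holomorphic forms. The Lefschetz theorem on $(1,1)$-classes then provides the cycles.

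For the tenfolds we obtain the following.

\begin{corollary}\label{cor:main}
Let $T(z)$ be a Satake tenfold for $\QQ(\sqrt{-1})$ or $\QQ(\sqrt{-3})$. Then:
\begin{itemize}
\item every $\SU(V)$-invariant class on a power of $T(z)$ is algebraic, and in particular so is the quartic class $\kappa(z)$;
\item if $z$ is Hodge generic, the Hodge conjecture and the general Hodge conjecture hold for all powers of $T(z)$.
\end{itemize}
\end{corollary}

We are not able to remove the restrictions on $K$ and $n$. The last section explains where they are used.

\subsection*{Notation and conventions}
Varieties are reduced quasi-projective schemes over $\CC$, and (co)homology has rational coefficients unless stated otherwise. The general Hodge conjecture is understood in Grothendieck's form: a sub-Hodge structure $P\subset H^i(Y)$ with $P^{p,q}=0$ for $p<c$ is supported in codimension $c$.

We let $\mathsf M$ be the category of homological motives generated by abelian varieties. It contains the motives of products of curves. With the usual change of signs in the commutativity constraint, it is a semisimple Tannakian category whose fibre functor is Betti cohomology \cite{Lie68,Jan92}. An object of $\mathsf M$ is \emph{of curve type} if it is isomorphic to $\h^1(J)$ for an abelian variety $J$. If $W$ is of curve type, so are $W^\vee(-1)$ and all direct summands of $W$. Every morphism of Hodge structures between motives of curve type is algebraic.

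\section{The construction}\label{sec:construction}

Let $m$ be $4$ or $6$, let $K=\QQ(\mu_m)$ with $\tau$ the inclusion in $\CC$, and put $e=m/2-1$. Choose eight distinct points $b_1,\dots,b_8\in\PP^1$. With $x=(x_0:x_1)$, set
\[
f(x)=\prod_{j=1}^4\det(x,b_j),\qquad g(x)=\prod_{j=5}^8\det(x,b_j).
\]
We consider the smooth projective curves
\[
C\colon\ y^m=f(x)g(x)^e,\qquad\qquad E\colon\ w^m=s(1-s)^e,
\]
where $y$ has degree $2$ in $x$. They are $\mu_m$-covers of $\PP^1$, branched over the $b_j$ and over $\{0,1,\infty\}$ respectively. We denote by $C^\circ$ and $E^\circ$ the complements of the ramification points. We let $\zeta\in\mu_m$ act by $y\mapsto\zeta^{-1}y$ and by $w\mapsto\zeta w$.

Let $V_C\subset H^1(C)$ be the part on which $\mu_m$ acts through its two faithful characters. It is a $K$-vector space of dimension $8-2=6$. A holomorphic form in $(V_C)_\tau$ is the product of $(x_0dx_1-x_1dx_0)/y$ with a rational function of $x$ without poles. Hence $(V_C)_\tau$ has Hodge numbers $h^{1,0}=1$ and $h^{0,1}=5$, and the cup product defines a hermitian form $h_C$ of signature $(1,5)$ on $V_C$.

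The curve $E$ has genus one, and $H^1(E)_\tau$ is spanned by the holomorphic form $w\,ds/(s(1-s))$. It is therefore an elliptic curve as in the introduction.

For $k=2,3$, the group $\mu_m^{2k-1}\rtimes\mathfrak S_k$ acts on $C^k\times E^{k-1}$, where $\mathfrak S_k$ permutes the copies of $C$. Multiplying the $2k-1$ roots of unity gives a homomorphism from this group to $\mu_m$, whose kernel we call $\Gamma_k$. Let $\pi_k$ be the idempotent of the rational group algebra which corresponds to the two faithful characters of this quotient $\mu_m$. By the K\"unneth formula,
\begin{equation}\label{eq:M}
M_k\coloneqq\pi_kH^{2k-1}(C^k\times E^{k-1})=\textstyle\bigwedge_K^kV_C\otimes_KH^1(E)^{\otimes_K(k-1)}.
\end{equation}

We now describe the quotients by $\Gamma_k$. Identify $\operatorname{Sym}^k\PP^1$ with the space $\PP^k$ of binary forms $u$ of degree $k$, and put $\ell_j(u)=u(b_j)$. Any $k+1$ of these eight linear forms are independent. On $C^k$ we have
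\begin{equation}\label{eq:norm}
(y_1\cdots y_k)^m=FG^e,\qquad F=\ell_1\ell_2\ell_3\ell_4,\quad G=\ell_5\ell_6\ell_7\ell_8.
\end{equation}
This passage from exterior powers to hyperplane arrangements is classical, see \cite{Sch88,MSTY}. The substitutions below are modelled on the inductive structure of Fermat varieties \cite{SK79}.

\begin{lemma}\label{lem:two}
The quotient $(C^2\times E)/\Gamma_2$ is birational to a family of del Pezzo surfaces of degree two over a curve.
\end{lemma}

\begin{proof}
Its function field is generated by $u$, $s$ and $\rho=y_1y_2/w$, where $\rho$ has degree $2$ in $u$. Put $\lambda=(1-s)\rho^2/G$. By \eqref{eq:norm} we have $\lambda^{m/2}=(1-s)F/(sG)$. We may thus eliminate $s$, and we are left with the equation
\[
\rho^2=\lambda\bigl(G+\lambda^{-m/2}F\bigr).
\]
The quartics $F$ and $G$ meet transversally in $16$ points. So for general $\lambda$ this is a double plane branched along a smooth quartic.
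\end{proof}

For $k=3$, consider the quadratic forms $Q_i=\ell_{2i-1}\ell_{2i}$ on $\PP^3$, for $i=1,\dots,4$, and the web
\[
Q_a=a_1Q_1-a_2Q_2+a_3Q_3-a_4Q_4.
\]
The $Q_i$ have rank two. They are linearly independent, since there are points at which three of them vanish and the fourth does not. Define a three-dimensional torus $B$ and a fivefold $X$ by
\begin{align*}
B&=\{(a_1:a_2:a_3:a_4:r)\in\PP^4\mid r^m=a_1a_2(a_3a_4)^e\neq0\},\\
X&=\{(a:r,\,u)\in B\times\PP^3\mid Q_a(u)=0\}.
\end{align*}
The group $\mu_m$ acts on both by multiplying $r$. We write $\iota$ for the involution $r\mapsto-r$, and a superscript $-$ for its $(-1)$-eigenspace.

\begin{lemma}\label{lem:three}
The quotient $\bigl((C^\circ)^3\times(E^\circ)^2\bigr)/\Gamma_3$ is $\mu_m$-equivariantly isomorphic to an open subset $X^\circ$ of $X$.
\end{lemma}

\begin{proof}
Let $(s,w)$ and $(s',w')$ be the coordinates on the two copies of $E^\circ$. By \eqref{eq:norm}, the formula
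\[
(a_1:a_2:a_3:a_4:r)=\Bigl(\frac{s}{Q_1}:\frac{s'}{Q_2}:\frac{1-s}{Q_3}:\frac{1-s'}{Q_4}:\frac{ww'}{y_1y_2y_3}\Bigr)
\]
defines a $\Gamma_3$-invariant morphism to $X$. Its image lies in the open subset $X^\circ$ where the $\ell_j$ and $a_1Q_1+a_3Q_3$ do not vanish.

Let $U\subset\PP^3$ be the complement of the eight planes. The functions
\[
s=\frac{a_1Q_1}{a_1Q_1+a_3Q_3},\qquad s'=\frac{a_2Q_2}{a_2Q_2+a_4Q_4}
\]
make $X^\circ$ a $\mu_m$-torsor over $U\times(\PP^1\setminus\{0,1,\infty\})^2$. This base is also the quotient of $\bigl((C^\circ)^3\times(E^\circ)^2\bigr)/\Gamma_3$ by $\mu_m$. Our morphism is $\mu_m$-equivariant, so its source is a torsor as well, and it is an isomorphism.
\end{proof}

\section{The fivefold as a quadric bundle}

The aim of this section is to bound the support of the Hodge structures \eqref{eq:M}.

\begin{proposition}\label{prop:coniveau}
For $k=2,3$, the subspace $M_k\subset H^{2k-1}(C^k\times E^{k-1})$ is supported in codimension $k-1$.
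\end{proposition}

Support in codimension two is not a birational notion, so we need to keep track of the boundary strata. For a variety $Z$, let $h_i(Z)=W_{-i}H_i^{\mathrm{BM}}(Z)$ be the part of lowest weight of its Borel--Moore homology. We omit Tate twists in this section. For $i=2j-1$, let $g_i(Z)$ be the quotient of $h_i(Z)$ by the images of the groups $h_i(Z')$, where $Z'\subset Z$ runs over the closed subsets of dimension at most $j$. The proposition says that $\pi_kg_{2k-1}(C^k\times E^{k-1})=0$.

We will use the following standard consequences of mixed Hodge theory, see \cite{Del74} and \cite[\S7]{Jan90}.
\begin{enumerate}
\item[(a)] For $Z'\subset Z$ closed, the sequence $h_i(Z')\to h_i(Z)\to h_i(Z\setminus Z')\to0$ is exact. Taking closures of supports, the same holds for $g_i$.
\item[(b)] A proper surjective morphism induces surjections on $h_i$ and $g_i$. For a finite group $\Gamma$ acting on $Z$, we have $g_i(Z/\Gamma)=g_i(Z)^\Gamma$.
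\item[(c)] We have $g_{2j-1}(Z)=0$ if $\dim Z\leq j$. We also have $g_1(Z)=0$ for every $Z$, by (a), (b) and the weak Lefschetz theorem.
\item[(d)] Pull-back along a smooth morphism of relative dimension $d$ induces a map $g_i\to g_{i+2d}$, which is onto for $Z\times\mathbb A^d\to Z$. The first Chern class of a line bundle induces a map $g_i\to g_{i-2}$. This follows from (a), as the line bundle is trivial on a dense open subset of any given support.
\end{enumerate}
By (a) and (c), the group $g_3$ is a birational invariant of threefolds.

\begin{lemma}\label{lem:pencil}
Let $N$ be a threefold, each component of which dominates a curve $\Lambda$. Let a finite group $\Gamma$ act on $N$ over $\Lambda$, and let $\pi\in\QQ[\Gamma]$ be an idempotent. Assume that $\pi$ annihilates the holomorphic $2$-forms on a smooth projective model of the general fibre. Then $\pi g_3(N)=0$.
\end{lemma}

\begin{proof}
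After changing the model equivariantly and shrinking $\Lambda$, we may assume that $\Lambda$ is smooth and affine and that $p\colon N\to\Lambda$ is smooth and projective. By (a), it is enough to show that $\pi H^3(N)$ vanishes on a dense open subset. The Leray spectral sequence gives
\[
0\to H^1(\Lambda,R^2p_*\QQ)\to H^3(N)\to H^0(\Lambda,R^3p_*\QQ)\to0.
\]
Let $\xi$ be a $\Gamma$-invariant relatively ample divisor class. By the hard Lefschetz theorem on the fibres, $\xi\cup H^1(N)$ surjects onto the last term, and these classes vanish on a dense open subset. It remains to treat $H^1(\Lambda,\pi R^2p_*\QQ)$.

The variation $\pi R^2p_*\QQ$ has type $(1,1)$, so it is spanned by classes of divisors on the geometric generic fibre. Let $N'\subset N$ be the complement of the closures of finitely many such divisors. Shrink $\Lambda$ so that $p'\colon N'\to\Lambda$ is a topological fibration. The map $\pi R^2p_*\QQ\to R^2p'_*\QQ$ is then zero. By functoriality of the sequence above, $H^1(\Lambda,\pi R^2p_*\QQ)$ maps to zero in $H^3(N')$.
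\end{proof}

Let $\Delta(a)=\det Q_a$. This quartic form is not zero, because $\ell_1\ell_2-\ell_3\ell_4$ is non-degenerate. Let $B'\subset B$ be the open subset where $\Delta\neq0$. The two rulings of the smooth fibres of $X\to B$ are parametrized by the \'etale double cover
\[
N\to B',\qquad v^2=\Delta(a).
\]
We let $\iota$ act on $N$ by changing the sign of $r$ and fixing $v$. The next lemma is the main point of the proof.

\begin{lemma}\label{lem:key}
We have $g_3(N)^-=0$.
\end{lemma}

\begin{proof}
Consider the $\iota$-invariant function $\lambda=r^2/(a_3a_4)$ on $N$. The equation of $B$ reads $\lambda^{m/2}=a_1a_2/(a_3a_4)$. Hence the general fibre $N_\lambda$ is the cover
\[
r^2=\lambda a_3a_4,\qquad v^2=\Delta(a),
\]
with group $(\mathbb Z/2)^2$, of a dense open subset of the smooth quadric
\[
P=\{a_1a_2=\lambda^{m/2}a_3a_4\}\subset\PP^3.
\]
By Lemma \ref{lem:pencil}, it suffices to prove that a smooth projective model of $N_\lambda$ has no non-zero $\iota$-anti-invariant holomorphic $2$-form.

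Let $\Omega$ be a nowhere vanishing section of $\omega_P(2)$. After decomposing under $v\mapsto-v$, we may assume that such a form is
\[
\frac{\varphi_1\Omega}{r}\qquad\text{or}\qquad\frac{\varphi_2\Omega}{rv},
\]
where $\varphi_1$ and $\varphi_2$ are rational sections of $\mathcal O_P(-1)$ and $\mathcal O_P(1)$. A holomorphic $2$-form on a compact surface is square integrable. So in local trivializations on $P$, the functions $|\varphi_1|^2/|a_3a_4|$ and $|\varphi_2|^2/|a_3a_4\Delta|$ are locally integrable. In particular $\varphi_1$ and $\varphi_2$ have no poles. Therefore $\varphi_1=0$, and $\varphi_2$ is a linear form.

The four coordinate points of $\PP^3$ lie on $P$. At each of them $Q_a$ has rank two, so $\Delta$ vanishes there to order at least two. The section $a_3a_4=\lambda^{-m/2}a_1a_2$ of $\mathcal O_P(2)$ also vanishes to order two at each of them. In local coordinates $t\in\CC^2$ centred at such a point, we thus have $|a_3a_4\Delta|=O(|t|^4)$. Since $|t|^{-4}$ is not integrable near the origin of $\CC^2$, the form $\varphi_2$ vanishes at the point. A linear form vanishing at the four coordinate points is zero.
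\end{proof}

\begin{lemma}\label{lem:bundle}
We have $g_5(X)^-=0$.
\end{lemma}

\begin{proof}
By (a), we may treat separately the parts of $X$ which lie over $B'$ and over $B\setminus B'$.

The set $B\setminus B'$ has dimension at most two. We can stratify it so that each stratum has a finite \'etale cover $Z$ over which $Q_a$ is equivalent to a constant non-zero quadratic form. The pull-back of $X$ to $Z$ is then the product of $Z$ with a fixed quadric, possibly singular. Such a quadric is stratified by affine spaces of dimension $d\leq2$. By (d), the group $g_5(Z\times\mathbb A^d)$ is a quotient of $g_{5-2d}(Z)$, which is zero by (c). Using (a) and (b), we see that $g_5$ vanishes for the part of $X$ over $B\setminus B'$.

For the part over $B'$, it suffices by (b) to consider $q\colon X\times_BN\to N$. This is the fibre product of two smooth conic bundles, one for each ruling. Their relative anticanonical classes $\xi_1$ and $\xi_2$ are $\iota$-invariant, and $1,\xi_1,\xi_2,\xi_1\xi_2$ restrict to a basis of the cohomology of every fibre. The Leray--Hirsch theorem gives
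\[
h_5(X\times_BN)=q^*h_1(N)\oplus\xi_1q^*h_3(N)\oplus\xi_2q^*h_3(N)\oplus\xi_1\xi_2q^*h_5(N).
\]
By (d), the group $g_5(X\times_BN)^-$ is generated by images of $g_1(N)$, $g_3(N)^-$ and $g_5(N)$. The first and the last vanish by (c), and the second by Lemma \ref{lem:key}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:coniveau}]
For $k=2$, Lemmas \ref{lem:two} and \ref{lem:pencil} give $g_3\bigl((C^2\times E)/\Gamma_2\bigr)=0$, and we conclude by (b).

For $k=3$, put $O=(C^\circ)^3\times(E^\circ)^2$. Every point of $C\setminus C^\circ$ or $E\setminus E^\circ$ has a non-trivial stabilizer in $\mu_m$. So no faithful character occurs in the homology of these finite sets, and by the K\"unneth formula $\pi_3$ annihilates the homology of the complement of $O$. By (a), (b) and Lemma \ref{lem:three},
\[
\pi_3g_5(C^3\times E^2)=\pi_3g_5(O)\subset g_5(X^\circ)^-.
\]
The inclusion holds because a faithful character of $\mu_m$ sends $-1$ to $-1$. The last group is a quotient of $g_5(X)^-$, which is zero by Lemma \ref{lem:bundle}.
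\end{proof}

\section{Conclusion of the proof}

Let $(V,h)$ be as in Theorem \ref{thm:main}, and let $z\in\BB$. We put $\chi=\h^1(E)$, which is invertible for the tensor product over $K$. For $0\leq k\leq n+1$, we define the motive with $K$-action
\[
W_k(z)=\textstyle\bigwedge_K^k\h^1(A_1(z))\otimes_K\chi^{k-1}\,(k-1)\ \in\ \mathsf M.
\]
Its realization is $H^1(A_k(z))$. Consequently $s_k$ is algebraic if and only if $W_k(z)$ is of curve type. The motives $W_0(z)$ and $W_1(z)$ are clearly of curve type.

\begin{lemma}\label{lem:disc}
If $n=5$, the hermitian spaces $(V,h)$ and $(V_C,h_C)$ are isometric.
\end{lemma}

\begin{proof}
By Landherr's theorem \cite{Lan36}, a hermitian space over $K$ is determined by its signature and its determinant modulo norms. So we must show that $-\det h_C$ is a norm. The dimension being even, we may replace $h_C$ by any non-zero rational multiple.

Let $p=2$ if $m=4$ and $p=3$ if $m=6$, and put $R=\mathcal O_K[1/p]$. The cover $C^\circ$ defines a rank one local system $\mathcal L$ of $R$-modules on $\PP^1\setminus\{b_1,\dots,b_8\}$, and $V_C=H^1(\mathcal L)\otimes_RK$. For each local monodromy $\zeta$, the element $1-\zeta$ is a unit of $R$. Hence $H^1_c(\mathcal L)=H^1(\mathcal L)$, this $R$-module is free, and Poincar\'e duality gives a perfect skew-hermitian form on it.

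Dividing this form by the unit $\sqrt{-1}$ or $\sqrt{-3}$, we get a rational multiple of $h_C$ whose determinant is a rational unit of $R$. This determinant is negative because of the signature, so it equals $-p^j$ for some integer $j$. Finally, $p$ is the norm of $1+\sqrt{-1}$ or of $\sqrt{-3}$.
\end{proof}

\begin{proposition}\label{prop:curvetype}
If $n=5$, then $W_k(z)$ is of curve type for all $z\in\BB$ and all $k$.
\end{proposition}

\begin{proof}
We start with $k=2,3$. Suppose first that $z$ corresponds to $(V_C)^{1,0}_\tau$ under an isometry $V\cong V_C$. Then $W_k(z)(1-k)$ is the summand of $\h^{2k-1}(C^k\times E^{k-1})$ cut out by $\pi_k$.

By Proposition \ref{prop:coniveau} and (b), there is a morphism $Z\to C^k\times E^{k-1}$, with $Z$ smooth and projective of pure dimension $k$, such that $M_k$ lies in the Gysin image of $H^1(Z)$. Let $J$ be the product of the Albanese varieties of the components of $Z$. We get a morphism $\h^1(J)\to W_k(z)$ which is surjective in cohomology. Since $\mathsf M$ is semisimple, $W_k(z)$ is a summand of $\h^1(J)$.

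The period map $(b_1,\dots,b_8)\mapsto(V_C)_\tau^{1,0}$, from the universal cover of the moduli space $M_{0,8}$ to the five-dimensional ball, is a local isomorphism \cite[\S3]{DM86}. By Lemma \ref{lem:disc}, it follows that $s_k$ is algebraic on a non-empty open subset of $\BB$.

Now take the quotient of $\BB$ by a sufficiently small arithmetic subgroup of $\SU(V)$. It is a smooth connected quasi-projective variety, over which the $A_k(z)$ form abelian schemes and $s_k$ is a flat family of Hodge classes. By properness of the relative Hilbert schemes, the locus where this class is algebraic is a countable union of closed algebraic subsets. It has non-empty interior, so by Baire's theorem it is the whole variety. This settles $k=2,3$.

For the other values of $k$, fix $z$ and put $D=\bigwedge^6_K\h^1(A_1(z))\otimes_K\chi^4\,(5)$. This motive has rank one over $K$ and Hodge type $(0,0)$. The wedge product gives perfect $K$-bilinear pairings in $\mathsf M$,
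\begin{equation}\label{eq:pairing}
W_k(z)\otimes_KW_{6-k}(z)\to D(-1).
\end{equation}
By semisimplicity, the case $k=3$ shows that $D(-1)$ is a summand of $W_3(z)\otimes W_3(z)$, and hence of $\h^2(A_3(z)\times A_3(z))$. Its realization consists of Hodge classes, which are algebraic by the Lefschetz theorem on $(1,1)$-classes. Therefore $D$ is the trivial motive $K$. Now \eqref{eq:pairing} gives $W_k(z)\cong W_{6-k}(z)^\vee(-1)$, which is of curve type for $k=4,5,6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
For $n=5$, part (1) of the theorem is Proposition \ref{prop:curvetype}. For $n\leq4$, consider the six-dimensional hermitian space
\[
V'=V\perp\langle-|\det h|,-1,\dots,-1\rangle .
\]
It has signature $(1,5)$ and determinant $-(\det h)^2$. The line $z$ is positive in $V'_\tau$, and $W_k(z)$ is a summand of the corresponding motive for $V'$. This proves (1).

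Assume now that $z$ is Hodge generic. Let $\mathcal G$ be the Tannaka group of the subcategory of $\mathsf M$ generated by $\h^1(A_1(z))$ and $\chi$. By (1), this subcategory contains the motives of all products of the $A_k(z)$. The group $\mathcal G$ contains the Mumford--Tate group $\mathrm{MT}$ of $A_1(z)\times E$, and we claim that the two are equal.

The actions of $K$ and the polarizations are algebraic. Hence $\mathcal G_\CC$ embeds in $\GL(V_\tau)\times\Gm\times\Gm$ through its action on $V_\tau$, $\chi_\tau$ and $\CC(-1)$. By (1) we have $W_{n+1}(z)\cong\chi$, so the image is contained in
\[
H=\{(\gamma,\alpha,\beta)\mid\det(\gamma)\,\alpha^{n-1}=\beta^n\}.
\]
This group is an extension of $\Gm\times\Gm$ by $\SL(V_\tau)$. Its subgroup $\mathrm{MT}_\CC$ contains $\SL(V_\tau)$, because $z$ is Hodge generic. It also surjects onto $\Gm\times\Gm$, which is the complexified Mumford--Tate group of $E$. Thus $\mathrm{MT}_\CC=\mathcal G_\CC=H$. All Hodge classes in our subcategory are therefore algebraic, which proves the Hodge conjecture for the products of the $A_k(z)$.

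For the general Hodge conjecture we follow Abdulali's method of domination \cite{Abd97,Abd}. Let $Y$ be a product of the $A_k(z)$, and let $P\subset H^i(Y)$ be an irreducible sub-Hodge structure with $P^{p,q}=0$ for $p<c$. Choose an irreducible $H$-submodule $\varrho$ of $P_\CC$. By highest weight theory, there are integers $n_1,\dots,n_n,j\geq0$ and $t$ such that $\varrho(t)$ is the Cartan component of
\[
\bigotimes_{k=1}^nH^1(A_k(z))_\tau^{\otimes n_k}\otimes L^{\otimes j},
\]
where $L$ is either $H^{1,0}(E)$ or $H^{0,1}(E)$. Put $l=j+\sum n_k$ and $Y'=E^j\times\prod A_k(z)^{n_k}$.

Choose a Borel subgroup which stabilizes $z$. For $1\leq k\leq n$, the highest weight vector of $H^1(A_k(z))_\tau$ then has type $(1,0)$, and the lowest weight vector has type $(0,1)$. The Cartan component contains the product of the highest weight vectors and the product of the lowest ones. So $\varrho(t)$ contains a non-zero vector of type $(l,0)$ or $(0,l)$. By Hodge symmetry $P^{t,l+t}\neq0$, and hence $t\geq c$.

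Since $P(t)$ is irreducible and has a complex constituent in common with $H^l(Y')$, there is a surjective morphism of Hodge structures $H^l(Y')\to P(t)$. It is algebraic, by what we have just proved. Let $Z\subset Y'$ be a smooth complete intersection of ample divisors, of dimension $l$. The Gysin map followed by the inverse of the Lefschetz isomorphism is a surjection $H^l(Z)\to H^l(Y')$, and it is algebraic by \cite{Lie68}. Thus $P$ is the image of $H^l(Z)$ under a cycle of codimension $l+t$ on $Z\times Y$. The projection of this cycle to $Y$ has codimension at least $t\geq c$, and it supports $P$. This proves (2).

A power of $T(z)$ is an isogeny factor of a power of $A_3(z)$, so the second assertion of Corollary \ref{cor:main} follows from (2). An $\SU(V)$-invariant class on a power of $T(z)$ remains a Hodge class over all of $\BB$. It is algebraic at the Hodge generic points, and hence everywhere, by the Hilbert scheme argument in the proof of Proposition \ref{prop:curvetype}.
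\end{proof}

\section{A conjecture}

Theorem \ref{thm:main} leaves open the following special case of the Hodge conjecture.

\begin{conjecture}\label{conj}
For every imaginary quadratic field $K$ and every hermitian space of signature $(1,n)$ over $K$, the isomorphisms $s_k$ are algebraic.
\end{conjecture}

The deduction of part (2) of Theorem \ref{thm:main} from part (1) uses no hypothesis on $K$ or $n$. Conjecture \ref{conj} would therefore give the general Hodge conjecture for all products of the $A_k(z)$ at Hodge generic points. The conjecture for a given space also implies it for all its subspaces of signature $(1,n')$. So, for fixed $K$, it would suffice to treat one space in each of infinitely many dimensions.

Our restrictions enter at two places.
\begin{enumerate}
\item[(i)] The periods of the curves $C$ fill an open subset of the Shimura variety only because $\QQ(\mu_m)$ is quadratic. This is why we obtain just two fields.
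\item[(ii)] The proof of Lemma \ref{lem:key} needs four quadrics of rank two in $\PP^3$, together with the relation $1+e=m/2$. This relation makes the cyclic cover quadratic on the members of the pencil $a_1a_2=t\,a_3a_4$.
\end{enumerate}
For $K=\QQ(\sqrt{-3})$ there are Deligne--Mostow families up to $n=9$, so the first obstacle disappears in that range. We do not know a substitute for Lemma \ref{lem:key} there, even for $(n,k)=(6,3)$.

\end{document}
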